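\documentclass{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tH}{\widetilde{\mathcal{H}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\bo}{\mathbf{o}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Deformed polynuclear growth and the directed landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $t$-PNG model of Aggarwal, Borodin, and Wheeler has Tracy--Widom one-point fluctuations for fixed $t$. We show that its height function converges to the directed landscape. After an explicit shift, this remains true as $t$ tends to $1$ with the time $N$, provided that $(1-t)^3N\to\infty$; this is the whole range preceding the KPZ equation regime.

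The $t$-PNG model is patience sorting in which each card skips a geometric number of piles. We also prove convergence to the directed landscape when this number has any fixed law with a finite moment of order greater than $5/3$, and we show that the exponent $5/3$ cannot be lowered. The proofs rest on a stochastic comparison between different laws and on a duality for the geometric one.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The \emph{$t$-deformed polynuclear growth} ($t$-PNG) model of Aggarwal--Borodin--Wheeler \cite{ABW} can be drawn in a quadrant. Each point of a Poisson process of intensity $1-t$, called a \emph{nucleation}, emits one ray to the north and one to the east. Two rays that meet cross with probability $t$ and annihilate otherwise. The height $\fH(x,y)$ counts the vertical rays that intersect $[0,x]\times\{y\}$. At $t=0$ this is the PNG droplet, whose fluctuations are described at one point by the Tracy--Widom GUE law \cite{BDJ}, at one time by the Airy$_2$ process \cite{PS}, and in full by the \emph{directed landscape} $\cL$ \cite{DOV,DV}.

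For fixed $t\in(0,1)$, the main theorem of \cite{ABW} gives the Tracy--Widom limit at one point. That paper also finds a one-point limit to the Kardar--Parisi--Zhang (KPZ) equation when $(1-t)^3N$ is of order one, and anticipates multi-point convergence to the Airy$_2$ process. Later work established a strong law and stationary measures \cite{DL}, large deviations \cite{DLM,CMR}, and local convergence \cite{BBBEJ}. To our knowledge, no multi-point fluctuation limit was known for $t>0$. The stochastic six-vertex model with fixed parameters converges to $\cL$ \cite{ACH1,ACH2}, but the $t$-PNG model is a degeneration of it that those results do not cover.

We treat the $t$-PNG model as one member of a larger family. Let $K$ be a positive integer random variable with finite mean. In the \emph{$K$-PNG model}, nucleations have intensity $1/\E K$ and carry independent copies of $K$, called \emph{marks}. A horizontal ray with mark $k$ crosses the first $k-1$ vertical rays that it meets and annihilates with the next one. The choice $\P[K=k]=(1-t)t^{k-1}$ gives the $t$-PNG model; for general $K$ we know of no exact formulas.

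For $\bp\le\bq$ in $\R^2$, let $\fH(\bp;\bq)$ be the height at $\bq$ obtained by using only the marked nucleations to the northeast of $\bp$. For other pairs set $\fH(\bp;\bq)=-\infty$. Define
\begin{equation}\label{scaling}
\begin{gathered}
\pi_N(z,s)=(sN+2zN^{2/3},\,sN),\qquad \ell_N(z,s)=2sN+2zN^{2/3},\\
\cH_N(\bp;\bq)=N^{-1/3}\big(\fH(\pi_N\bp;\pi_N\bq)-\ell_N(\bq-\bp)\big).
\end{gathered}
\end{equation}

Our first result, Theorem \ref{mainK} below, is that
\[
\cH_N\longrightarrow\cL\quad\text{in law, uniformly on compact sets, if $\E K^a<\infty$ for some $a>\tfrac53$.}
\]
This includes the $t$-PNG model for every fixed $t\in[0,1)$. If instead $\P[K>k]\sim k^{-5/3}$, then even the one-point convergence fails.

The second, Theorem \ref{maint}, lets $t$ depend on $N$. For the $t$-PNG model,
\[
\cH_N+\frac{\log N}{3N^{1/3}\log(1/t)}\longrightarrow\cL\quad\text{in finite-dimensional distributions, if $(1-t)^3N\to\infty$.}
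\]
In the same range, the model started from continuous initial data converges to the KPZ fixed point. The range is optimal, since the KPZ equation appears when $(1-t)^3N$ has a finite positive limit \cite[Theorem 5.4]{ABW}. We do not study multi-point limits in that regime, nor do we decide the borderline cases at the exponent $5/3$.

The main tool is the comparison inequality of Theorem \ref{compare}. It implies that at any fixed time the PNG droplet stochastically dominates every $K$-PNG droplet, as a process in space. Two ordered processes with the same one-point laws have the same law, so one-point limits can be upgraded to multi-point ones. A duality then gives one-point limits from general initial data, and these yield multi-time limits. The characterization of $\cL$ by Dauvergne--Zhang \cite{DZ} completes the proof.

Several ideas come from earlier work. Quastel--Sarkar \cite{QS} compared generators of exclusion processes through Duhamel's formula and energy estimates. Building on this, \cite{DZ} obtained $\cL$ for non-integrable perturbations of TASEP, in a perturbative regime and with random initial data. The new point here is that the Duhamel term has a sign. Combining an inequality with an equality in law is a device used in \cite{ACH2,DZ}. Our duality function is a version of the Hall--Littlewood Gibbs weight of Corwin--Dimitrov \cite{CD}, and is analogous to the orthogonal dualities of \cite{CFG}. The comparisons with bridges are in the spirit of Corwin--Hammond \cite{CH}. The one-point analysis refines that of \cite{Bor,ABW}, and chaining for directed metrics appears in \cite{DV}.

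Section \ref{Prelim} describes the dynamics and lists the results that we quote. Sections \ref{Comparison} and \ref{Duality} prove the comparison inequality and the duality. Section \ref{Geometric} analyzes geometric marks, and Section \ref{General} treats general marks. The main theorems are proved in Section \ref{Landscape}, and Appendix \ref{Sort} applies them to patience sorting.

Throughout, $(a;t)_\infty=\prod_{j\ge0}(1-at^j)$, and $\preceq$ denotes stochastic order between random objects. The constants $c,C>0$ may change from line to line.

\section{Preliminaries}\label{Prelim}

In this section we recast the model as a monotone evolution and state the results that we use from the literature.

\subsection{Profiles}

We regard the second coordinate as time. A \emph{profile} is a nondecreasing right-continuous function $h:\R\to\mathbb Z\cup\{-\infty\}$ that is finite exactly on a half-line $[x_0,\infty)$. Its jumps to the right of $x_0$, counted with multiplicity, are its \emph{particles}; they are the positions of the vertical rays.

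A nucleation at $x>x_0$ with mark $k$ adds a particle at $x$ and removes the $k$-th particle to the right of $x$, if there is one. Thus it leaves $h(y)$ unchanged for $y<x$, and replaces it by
\begin{equation}\label{phi}
\phi_{x,k}h(y)=\max\big\{h(y),\,\min\{h(y)+1,\,h(x)+k\}\big\}\qquad\text{for }y\ge x.
\end{equation}
The field $\fH(\bp;\cdot)$ is the evolution of the profile that equals $0$ on $[p_1,\infty)$, started at time $p_2$. We call it the \emph{droplet} from $\bp$, and write $\fH(x,y)=\fH(0,0;x,y)$.

The maps \eqref{phi} preserve the pointwise order and commute with adding constants. Hence
\begin{equation}\label{triangle}
\fH(\bo;\bp)+\fH(\bp;\bq)\le\fH(\bo;\bq).
\end{equation}
In particular, $\fH(\bp;\bq)$ is nondecreasing in $\bq$ and nonincreasing in $\bp$. The law of the model is invariant under translations and under $(x,y)\mapsto(ax,y/a)$, so the law of $\fH(x,y)$ depends only on $xy$.

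We write $\fH^t$ for the $t$-PNG model, and $\fH^0,\cH^0_N$ for the PNG model $K=1$. The maps $\phi_{x,1}$ commute with maxima. So the PNG evolution of $h$ from time $s$ to time $s'$ is
\begin{equation}\label{variational}
y\mapsto\max_x\big\{h(x)+\fH^0(x,s;y,s')\big\}.
\end{equation}

More generally, let $w=(w_1,w_2,\ldots)$ be nonnegative with $\sum kw_k<\infty$. In the \emph{$w$-dynamics}, nucleations with mark $k$ have intensity $w_k$. Set
\[
A_m(w)=\sum_{k\ge1}\min\{k,m\}\,w_k.
\]
For the $K$-PNG model, $A_m=1-c_m$, where $c_m=\E(K-m)_+/\E K$. For the $t$-PNG model, $c_m=t^m$.

\subsection{Quoted results}

The directed landscape \cite[Section 10]{DOV} is a random continuous function on $\R^4_\uparrow=\{(x,s;y,s'):s<s'\}$. It is translation invariant in law, has independent increments in time, and satisfies
\[
\cL(x,s;y,s'')=\max_z\big\{\cL(x,s;z,s')+\cL(z,s';y,s'')\big\}\qquad\text{for }s<s'<s''.
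\]
Both $s^{-1/3}\cL(0,0;s^{2/3}\,\cdot\,,s)$ and $s^{-1/3}\cL(s^{2/3}\,\cdot\,,0;0,s)$ have the law of the parabolic Airy$_2$ process $\cA$. The process $\cA(z)+z^2$ is stationary, with Tracy--Widom GUE marginal $F_{\mathrm{TW}}$.

By \cite[Lemma 10.4]{DOV}, for each $\eps>0$ we have, locally uniformly,
\begin{equation}\label{airyinc}
\P\big[|\cA(z)-\cA(z')|\ge\eps\big]=o(|z-z'|).
\end{equation}
By \cite[Corollary 10.7]{DOV}, for times in a bounded set there is a finite random $C$ such that
\begin{equation}\label{shape}
\Big|\cL(x,s;y,s')+\frac{(x-y)^2}{s'-s}\Big|\le C(1+|x|+|y|).
\end{equation}

\begin{prop}[{\cite[Theorem 1.7]{DV}}]\label{DVthm}
The fields $\cH_N^0$ converge in law to $\cL$, uniformly on compact subsets of $\R^4_\uparrow$.
\end{prop}

\begin{prop}[{\cite[Theorem 1.1 and Remark 1.2]{DZ}}]\label{DZthm}
Let $Q$ be a countable dense subgroup of $\R$, and let $\mathcal M$ be a random real function on $Q^4\cap\R^4_\uparrow$. Suppose that $\mathcal M$ satisfies \eqref{triangle} and has independent increments in time. Suppose also that $\mathcal M(\bp;\cdot)$ has the law of $\cL(\bp;\cdot)$ for each $\bp\in Q^2$. Then $\mathcal M$ is the restriction of a directed landscape.
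\end{prop}

Let $\lambda$ be a partition sampled from the Poissonized Plancherel measure with parameter $n^2$, so that $\lambda_1$ has the law of $\fH^0(n,n)$. By \cite[Lemma 7.1]{BDJ}, for $n\ge1$ and $u\ge0$,
\begin{equation}\label{pngtail}
\P\big[|\lambda_1-2n|\ge un^{1/3}\big]\le Ce^{-cu}.
\end{equation}
The set $\{\lambda_j-j\}$ contains $x$ with probability $\sum_{k\ge1}J_{x+k}(2n)^2$ \cite{BOO}. The addition formula for Bessel functions then gives
\[
\E\sum_{j\ge1}e^{u(\lambda_j-j)}=\frac{I_0\big(4n\sinh(u/2)\big)}{e^u-1}\qquad\text{for }u>0.
\]
Since $I_0(z)\le e^z/\sqrt z$, it follows that
\begin{equation}\label{expmoment}
\E\sum_{j\ge1}e^{u(\lambda_j-j-2n)}=O(1)\qquad\text{if $u$ is of order }n^{-1/3}.
\end{equation}

The next identity is the case of \cite[Theorem 5.1]{ABW} without sources, written as in the proof of Theorem 5.4 there. Set $F(u)=1/(-t^u;t)_\infty$.

\begin{prop}[\cite{ABW}]\label{ABWthm}
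For $t\in(0,1)$ and $r\in\R$,
\[
\E F\big(r-\fH^t(n,n)\big)=\E\prod_{j\ge1}\big(1+t^{r+j-1-\lambda_j}\big)^{-1}.
\]
\end{prop}

Finally, we record a consequence of Strassen's theorem.

\begin{lem}\label{order}
If random vectors in $\R^k$ satisfy $X\preceq Y$, and $Y_i\preceq X_i$ for each $i$, then $X$ and $Y$ have the same law.
\end{lem}

\begin{proof}
Couple them so that $X\le Y$. Since $X_i$ and $Y_i$ have the same law, they agree almost surely.
\end{proof}

\section{A Comparison Inequality}\label{Comparison}

In this section we find a class of measures preserved by every $w$-dynamics, and compare different dynamics started from such a measure.

\subsection{Monotone measures}

Fix $M>0$. The particles in $(0,M)$ evolve autonomously. Let $\Omega_k=\{0<\eta_1<\cdots<\eta_k<M\}$, and equip $\Omega=\bigsqcup_{k\ge0}\Omega_k$ with Lebesgue measure, giving the empty configuration mass $1$. We identify $\eta\in\Omega$ with its height function $h(x)=|\eta\cap(0,x]|$, and order $\Omega$ by the pointwise order of heights.

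The $w$-dynamics has the bounded generator
\[
\Lambda_wv(\eta)=\sum_kw_k\int_0^M\big(v(\phi_{x,k}\eta)-v(\eta)\big)\,dx.
\]
By \eqref{phi}, its semigroup $P^w_s$ preserves increasing functions. We write $a_i=\sum_{k>i}w_k$, so that $A_m=a_0+\cdots+a_{m-1}$.

\begin{definition}
A finite measure on $\Omega$ is \emph{monotone} if it has a density whose restriction to each $\Omega_k$ is increasing. Equivalently, moving a particle to the left does not decrease the density.
\end{definition}

\begin{lem}\label{preserve}
If $\mu$ is monotone, then so are $\mu P_s^w$ and $v\mu$, for every bounded increasing $v\ge0$. In particular, the law of the droplet at any time is monotone.
\end{lem}

\begin{proof}
The claim for $v\mu$ is clear, and the unit mass at the empty configuration is monotone. The operator $P^w_s$ is a Poisson mixture of powers of the one-nucleation kernel, so it suffices to treat a single nucleation.

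Let $p$ be the density of $\mu$. After one nucleation, the density at $\omega\in\Omega_m$ is proportional to
\begin{equation}\label{forward}
\sum_kw_k\int_0^M\mathbf 1_{h(z)\ge k}\;p(\psi_{z,k}\omega)\,dz+\sum_{i=0}^{m-1}a_i\,p\big(\omega\setminus\{\omega_{m-i}\}\big).
\end{equation}
Here $h$ is the height function of $\omega$, and $\psi_{z,k}$ adds a particle at $z$ and removes the $k$-th particle to its left. The first sum accounts for nucleations that removed a particle at $z$, and the second for those that removed none.

The map $\psi_{z,k}$ changes $h(y)$ only for $y<z$, where it replaces it by
\[
\min\big\{h(y),\,\max\{h(y)-1,\,h(z)-k\}\big\}.
\]
So it preserves the order, and it also preserves the number of particles. Deleting the particle of a given rank preserves the order as well. Thus each term of \eqref{forward} is increasing on $\Omega_m$.
\end{proof}

For $\omega\in\Omega$, let $\omega^j$ be $\omega$ with its $j$-th particle deleted, and set $\omega^j=\omega$ for $j>|\omega|$. Then $\omega^1\le\omega^2\le\cdots$. We adopt the convention $p(\omega^0)=0$.

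\begin{lem}\label{flux}
Let $p$ be the density of a monotone measure, and let $v$ be bounded and either increasing or decreasing. Then
\[
\int_\Omega p\,\Lambda_wv=\int_\Omega\ \sum_{1\le l\le j\le|\omega|}A_{j-l+1}(w)\,\big(p(\omega^l)-p(\omega^{l-1})\big)\big(v(\omega^{j+1})-v(\omega^j)\big)\,d\omega.
\]
\end{lem}

\begin{proof}
Change variables from $(\eta,x)$ to $\omega=\eta\cup\{x\}$ and the rank $i$ of $x$ in $\omega$. Then $\eta=\omega^i$ and $\phi_{x,k}\eta=\omega^{i+k}$. Telescoping $v(\omega^{i+k})-v(\omega^i)$ gives
\[
\int_\Omega p\,\Lambda_wv=\int_\Omega\ \sum_{1\le i\le j\le|\omega|}a_{j-i}\,p(\omega^i)\big(v(\omega^{j+1})-v(\omega^j)\big)\,d\omega.
\]
Now write $p(\omega^i)=\sum_{l\le i}\big(p(\omega^l)-p(\omega^{l-1})\big)$ and sum over $i$. All terms have the same sign, which justifies the rearrangements.
\end{proof}

\begin{thm}\label{compare}
Suppose that $A_m(w)\ge A_m(w')$ for all $m\ge1$. If $\mu$ is monotone and $v$ is bounded and increasing, then $\mu P^w_sv\ge\mu P^{w'}_sv$ for all $s\ge0$.
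\end{thm}

\begin{proof}
By Duhamel's formula,
\[
\mu P^w_sv-\mu P^{w'}_sv=\int_0^s\mu P_u^w\,(\Lambda_w-\Lambda_{w'})\,P^{w'}_{s-u}v\;du.
\]
The measure $\mu P_u^w$ is monotone and the function $P^{w'}_{s-u}v$ is increasing. So the integrand is nonnegative by Lemma \ref{flux}.
\end{proof}

Since $1-c_m\le1$, the PNG dynamics dominates every $K$-PNG dynamics started from the same monotone measure.

\subsection{Comparison with bridges}

Monotonicity also gives spatial regularity.

\begin{lem}\label{bridge}
Let $h$ be sampled from a monotone probability measure, and let $0\le a<b\le M$.
\begin{enumerate}
\item Condition on the particles outside $(a,b]$ and on $m=h(b)-h(a)$. Then $h-h(a)$ on $[a,b]$ stochastically dominates the counting function of $m$ independent uniform points in $(a,b]$.
\item For every $\theta\in\R$,
\begin{align*}
\P\big[\exists\,x\ge b:\ h(x)>h(a)+\theta(x-a)\big]&\le2\,\P\big[h(b)>h(a)+\theta(b-a)-1\big],\\
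\P\big[\exists\,x\le a:\ h(x)>h(b)+\theta(x-b)\big]&\le2\,\P\big[h(a)>h(b)+\theta(a-b)-1\big].
\end{align*}
\end{enumerate}
\end{lem}

\begin{proof}
Label the $m$ particles at random. Their conditional density on $(a,b]^m$ is nonincreasing in each coordinate, and so is any increasing function of $h$. The first part therefore follows from Harris' inequality.

For the first bound in the second part, it suffices to let $x$ range over a finite set. Let $\sigma$ be the largest $x$ in this set for which the inequality holds. The event $\{\sigma=x\}$ is determined by $h(a)$ and by $h$ on $[x,M]$. A binomial variable is at least the integer part of its mean with probability at least $1/2$. By the first part applied to $(a,x]$, with conditional probability at least $1/2$ the value $h(b)+1$ thus lies above the chord of $h$ between $a$ and $x$. This chord has slope greater than $\theta$, which gives the bound. The second bound is proved in the same way, using the smallest $x$.
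\end{proof}

\section{Duality}\label{Duality}

In this section we show that the $t$-PNG model is dual to its reflection. Fix $t\in(0,1)$, an integer $r$, and an interval $[x_0,M]$.

Let $h$ be a profile that is finite on this interval. Let $\xi\subset(x_0,M)$ be a finite set containing no particle of $h$, and put $g(x)=|\xi\cap(x,M]|$. The \emph{gap} $G=r-h-g$ steps down at the particles of $h$ and up at the points of $\xi$. A multiple particle counts as several consecutive steps. Define
\begin{equation}\label{Ddef}
\begin{aligned}
D(h,g)&=(t^{G(x_0)+1};t)_\infty\prod_{\text{down steps }m\to m-1}(1-t^m)\\
&=(t^{G(M)+1};t)_\infty\prod_{\text{up steps }m-1\to m}(1-t^m).
\end{aligned}
\end{equation}
The two expressions agree, as one sees by applying $(t^m;t)_\infty=(1-t^m)(t^{m+1};t)_\infty$ at each step of $G$. They vanish unless $G\ge0$ everywhere, and otherwise all of their factors lie in $(0,1]$. The second expression shows that $D$ is decreasing in $h$, and that
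\[
D(h,0)=(t^{r-h(M)+1};t)_\infty.
\]

In the \emph{reflected} $t$-PNG dynamics, a nucleation adds a point to $\xi$ and removes the $K$-th point to its left, if there is one. Let $g_s$ be this process started from $\xi=\emptyset$; we call it the \emph{reflected droplet}. Let $\Lambda^t$ and $\check\Lambda^t$ be the $t$-PNG generator acting on $h$ and the reflected one acting on $g$.

\begin{prop}\label{duality}
We have
\[
\Lambda^tD=\check\Lambda^tD=-(1-t)\,D\int_{x_0}^Mt^{G(x)}\,dx.
\]
Consequently, if $h_s$ is the $t$-PNG evolution of $h$, then $\E D(h_s,0)=\E D(h,g_s)$.
\end{prop}

\begin{proof}
Consider a nucleation at $x$, and use the first expression in \eqref{Ddef}. The new particle contributes the factor $1-t^{G(x)}$, and the factors to its left do not change.

Suppose that the horizontal ray reaches a particle whose factor is $1-t^m$. With probability $1-t$ it removes this particle, and all later factors are unchanged. With probability $t$ it continues, and the factor becomes $1-t^{m-1}$. Since
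\[
(1-t)+t(1-t^{m-1})=1-t^m,
\]
induction from the right shows that the mean of the product of the factors to the right of $x$ is unchanged. Thus, averaged over its mark, the nucleation multiplies $D$ by $1-t^{G(x)}$. This gives the formula for $\Lambda^tD$.

The formula for $\check\Lambda^tD$ follows in the same way from the second expression. Taking the two processes independent, we deduce that $\E D(h_u,g_{s-u})$ does not depend on $u$.
\end{proof}

\section{Geometric Marks}\label{Geometric}

In this section we study the $t$-PNG model at one point, at one time, and from general initial data. We set
\begin{equation}\label{nu}
\nu=\frac1{\log(1/t)},\qquad\kappa=\frac{N^{1/3}}\nu,\qquad d_N=\frac{\nu\log N}3.
\end{equation}
Then $t^{d_N}=N^{-1/3}$ and $\nu\le(1-t)^{-1}\le\nu+1$. The condition $(1-t)^3N\to\infty$ is equivalent to $\kappa\to\infty$.

\subsection{One-point estimates}

\begin{lem}\label{onepoint}
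The following hold for the $t$-PNG model.
\begin{enumerate}
\item There are absolute constants such that, for all $t\in(0,1)$, $n\ge1$, and $u\ge0$,
\[
\P\big[\fH^t(n,n)\le2n-u-\nu\log(2\nu+2)\big]\le C\exp\Big(-\frac{cu}{n^{1/3}+\nu}\Big).
\]
\item If $\kappa\to\infty$ and $n/N\to s>0$, then $N^{-1/3}\big(\fH^t(n,n)+d_N-2n\big)$ converges in law to $s^{1/3}\cA(0)$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $F$ is increasing. With $S=t^a/(1-t)$, it satisfies $1-S\le F(a)\le(1+S)^{-1}$. In particular, $F(\nu\log(2\nu+2))\ge\frac12$. By Proposition \ref{ABWthm} with $r=2n-u$, the probability in the first part is thus at most
\[
2\,\E(1+t^{r-\lambda_1})^{-1}\le2\,\P[\lambda_1\le2n-u/2]+2e^{-u/(2\nu)}.
\]
The first part now follows from \eqref{pngtail}.

If $\kappa\to\infty$ and $a=d_N+bN^{1/3}$, then $\kappa^{-1}e^{-\kappa b}\le S\le e^{-\kappa b}$ for large $N$. Hence
\begin{equation}\label{Fstep}
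F(d_N+bN^{1/3})\to\mathbf 1_{b>0}\qquad\text{for }b\ne0.
\end{equation}
Take $r=2n+uN^{1/3}$, and put $e_j=N^{-1/3}(r+j-1-\lambda_j)$. The product in Proposition \ref{ABWthm} is $\prod_j(1+e^{-\kappa e_j})^{-1}$.

If $e_1\le-\eps$, this product is at most $e^{-\kappa\eps}$. If $e_1\ge\eps$, it is at least $1-e^{-(\kappa-1)\eps}\sum_je^{-e_j}$, and the last sum has bounded mean by \eqref{expmoment}. By the Tracy--Widom limit for $\lambda_1$, we get $\E F(r-\fH^t(n,n))\to\P[s^{1/3}\cA(0)\le u]$. Together with \eqref{Fstep}, this proves the second part.
\end{proof}

\subsection{Convergence at one time}

The next proposition applies to any sequence of $K$-PNG models, where $K$ may depend on $N$, and to any real numbers $d_N$. Set
\[
\tH_N=\cH_N+N^{-1/3}d_N,\qquad\sh_N^s(z)=\tH_N(0,0;z,s).
\]

\begin{prop}\label{onetime}
Suppose that $\sh_N^s(z)$ converges in law to $\cL(0,0;z,s)$ for every $z\in\R$ and $s>0$.
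\begin{enumerate}
\item For all $\eps,\theta>0$ there is a constant $C$ such that, for every $s>0$,
\[
\limsup_{N\to\infty}\P\Big[\sup_z\big\{s^{-1/3}\sh_N^s(s^{2/3}z)+\theta|z|\big\}>C\Big]\le\eps.
\]
\item The process $\sh^s_N$ converges in law to $\cL(0,0;\cdot,s)$, uniformly on compact sets.
\end{enumerate}
\end{prop}

\begin{proof}
Put $f(z)=s^{-1/3}\sh_N^s(s^{2/3}z)$. For every $s$, its one-point laws converge to those of $\cA$. The second part of Lemma \ref{bridge} applies to $f$, with the error $1$ replaced by $o(1)$, and its bounds do not depend on $M$.

As $a\to\infty$, the difference $\cA(a+1)-\cA(a)$ tends to $-\infty$ in probability. So we can fix $a$ such that, with probability at least $1-\eps/4$ for large $N$, we have $f(z)\le f(a)-\theta(z-a)$ for all $z\ge a+1$. The symmetric bound holds for $z\le-a-1$. Applying the lemma to the points $-a-2$ and $-a-1$, with a large slope, bounds $f$ from above on $[-a-1,a+1]$. This proves the first part.

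Next fix $\delta\in(0,s)$, and replace the dynamics after time $\delta N$ by an independent PNG dynamics. Theorem \ref{compare} and \eqref{variational} give
\begin{equation}\label{restart}
\sh_N^s\preceq\sup_z\big\{\sh_N^\delta(z)+\cH^0_N(z,\delta;\cdot,s)\big\}.
\end{equation}
By the first part, with probability at least $1-2\eps$ we have $\sh_N^\delta(z)\le C\delta^{1/3}-\delta^{-1/3}|z|$ for all $z$. Here $C$ does not depend on $\delta$.

The process $z\mapsto\cH^0_N(z,\delta;y,s)$ is a PNG droplet rotated by $180^\circ$, so it also obeys the first part. Proposition \ref{DVthm} then gives, jointly for finitely many $y$,
\[
\sup_z\big\{C\delta^{1/3}-\delta^{-1/3}|z|+\cH_N^0(z,\delta;y,s)\big\}\to\sup_z\big\{C\delta^{1/3}-\delta^{-1/3}|z|+\cL(z,\delta;y,s)\big\}
\]
in law. By continuity and \eqref{shape}, the right side tends to $\cL(0,0;y,s)$ as $\delta\to0$. Letting $\eps\to0$, we see that every finite-dimensional subsequential limit of $\sh^s_N$ is dominated by $\cL(0,0;\cdot,s)$. By Lemma \ref{order}, the finite-dimensional distributions converge.

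It remains to bound oscillations. Consider a mesh $z_j=j\delta$ in a compact interval. By \eqref{airyinc}, each event $|\sh_N^s(z_j)-\sh_N^s(z_{j-1})|>\eps$ has limiting probability $o(\delta)$. By the second part of Lemma \ref{bridge} with slope $2\eps/\delta$, so does the event that $\sh_N^s$ exceeds $\sh_N^s(z_{j-1})+4\eps$ somewhere in $[z_j,z_{j+1}]$.

Finally, $[z_j,z_{j+1}]$ contains $(2\delta+o(1))N^{2/3}$ particles. By the first part of Lemma \ref{bridge} and Donsker's theorem, $\sh_N^s$ falls more than $\eps$ below its chord there with limiting probability at most $e^{-\eps^2/\delta}$. A union bound over the $O(1/\delta)$ values of $j$ gives tightness.
\end{proof}

Since the law of $\fH(x,y)$ depends only on $xy$, Lemma \ref{onepoint} verifies the hypothesis of this proposition for the $t$-PNG model whenever $\kappa\to\infty$, with $d_N$ as in \eqref{nu}.

\subsection{General initial data}

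Fix $s<s'$, a point $y$, and real numbers $b_N$. Given profiles $h_N$ at time $sN$, set
\[
f_N(z)=N^{-1/3}\big(h_N(sN+2zN^{2/3})-\ell_N(z,s)-b_N\big).
\]
We call these profiles \emph{admissible with limit $f$} if $f_N\to f$ locally uniformly, $f:\R\to\R$ is continuous, and $f_N(z)\le C(1+|z|)$ for all $z$ and $N$. Let $H_N$ be the height of the evolved profile at $\pi_N(y,s')$, and set
\[
X_N=N^{-1/3}\big(H_N-\ell_N(y,s')-b_N\big).
\]

\begin{prop}\label{general}
For the $t$-PNG model with $\kappa\to\infty$ and admissible profiles with limit $f$, the variable $X_N$ converges in law to $S=\sup_z\{f(z)+\cL(z,s;y,s')\}$.
\end{prop}

\begin{proof}
Fix $u\in\R$. We apply Proposition \ref{duality} for time $(s'-s)N$, with $x_0$ the left endpoint of $h_N$ and
\[
M=s'N+2yN^{2/3},\qquad r=\big\lfloor b_N+\ell_N(y,s')+d_N+uN^{1/3}\big\rfloor.
\]
One side of the duality is $\E(t^{r-H_N+1};t)_\infty$, where $r-H_N=d_N+(u-X_N)N^{1/3}+O(1)$. As in \eqref{Fstep}, the integrand tends uniformly to $1$ on $\{X_N\le u-\eps\}$ and to $0$ on $\{X_N\ge u+\eps\}$.

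Let $g$ be the reflected droplet on the other side. Define $g_N$ by
\[
g(sN+2zN^{2/3})=\ell_N(y-z,s'-s)+N^{1/3}g_N(z)-d_N.
\]
By Proposition \ref{onetime} and Skorokhod's theorem, we may assume along a subsequence that $g_N\to\cL(\cdot,s;y,s')$ locally uniformly. We may also assume that $g_N(z)\le C'-(C+1)|z|$, with a finite random $C'$. Then $\sup(f_N+g_N)\to S$. The gap satisfies
\begin{equation}\label{gapsize}
t^G=N^{-2/3}\exp\big(-\kappa(u-f_N-g_N+o(1))\big).
\end{equation}
It suffices to show that $D(h_N,g)$ tends to $0$ if $S>u$, and to $1$ if $S<u$.

If $S>u$, then $f_N+g_N\ge u+\eps$ on a fixed interval, for some $\eps>0$. This interval contains at least $cN^{2/3}$ particles of $h_N$. So \eqref{Ddef} and \eqref{gapsize} give $D\le\exp(-ce^{\kappa\eps/2})\to0$.

If $S<u$, then $f_N+g_N\le u-\eps$ everywhere, for some $\eps>0$. The first factor in \eqref{Ddef} tends to $1$, since $t^{G(x_0)}/(1-t)\to0$. For a particle at rescaled position $z$, let $\varphi\le f_N(z)$ be the rescaled height just after its step. The product of the remaining factors differs from $1$ by at most
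\[
N^{-2/3}\sum e^{-\kappa(u-\varphi-g_N(z))}\le e^{-(\kappa-1)\eps}N^{-2/3}\sum e^{\varphi+g_N(z)-u},
\]
where the sums run over the particles.

Distinct particles have distinct integer heights. So for $i\in\mathbb Z$ and $m\ge1$, at most $2N^{2/3}+mN^{1/3}+1$ of them have $z\in[i,i+1]$ and $\varphi\ge\sup_{[i,i+1]}f_N-m$. The last sum is therefore $O(N^{2/3}\sum_ie^{-|i|})$, and $D\to1$.
\end{proof}

\begin{cor}\label{asymono}
In the setting of Proposition \ref{general}, evolve two admissible sequences with limits $f'\le f$ using the same marked nucleations. Then $\P[X_N'>X_N+\eps]\to0$ for every $\eps>0$.
\end{cor}

\begin{proof}
The maximum of the two profiles is admissible with limit $f$. Its rescaled evolution $X_N''$ is at least $\max\{X_N,X_N'\}$, and it has the same limiting law as $X_N$. Hence $X''_N-X_N\to0$ in probability.
\end{proof}

Both results extend to random profiles that are independent of the later nucleations, provided that $f_N$ converges in law and the constant $C$ is tight. Indeed, along subsequences we may use Skorokhod's theorem and condition on the profiles.

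\section{General Marks}\label{General}

In this section we prove lower bounds for the $K$-PNG model by testing it against the duality function of a $t$-PNG model with $t$ close to $1$. We fix $K$ with $\E K^a<\infty$ for some $a>5/3$. Then
\[
c_m\le Cm^{-\alpha}\qquad\text{for some }\alpha\in(2/3,1).
\]

\subsection{A first bound}

A quantity is \emph{negligible} if it decays faster than every power of $n$. An event is \emph{overwhelming} if its complement has negligible probability. For $\beta>1/3$, let $\mathsf B(\beta)$ be the statement that
\[
\fH(n,n)=2n+O(n^\beta)\quad\text{on an overwhelming event}.
\]
Its upper half always holds, by Theorem \ref{compare} and \eqref{pngtail}.

Suppose that $\mathsf B(\beta)$ holds, and fix $y>0$. On an overwhelming event, we then have
\begin{equation}\label{barrier}
\fH(x,y)=2\sqrt{xy}+O(n^\beta)\qquad\text{for all $x\ge0$ with }xy\le n^2.
\end{equation}
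To see this, take a union bound over those $x$ for which $2\sqrt{xy}$ is an integer in $[n^\beta,2n+1]$, and interpolate by monotonicity. The same holds for $\fH(-x,-y;0,0)$.

\begin{lem}\label{base}
The statement $\mathsf B(5/6)$ holds.
\end{lem}

\begin{proof}
Take $m=\lceil n^{1/4}\rceil$ and $t=\max\{c_1,1/2\}^{1/m}$. For $j\le m$ we have $c_j\le t^j$, and for $j\ge m$ we have $c_j\le c_m$. So $1-c_j\ge(1-c_m)(1-t^j)$ for all $j$. Theorem \ref{compare} gives $\fH(n,n)\succeq\fH^t(n,(1-c_m)n)$. Since $nc_m=O(n^{5/6})$ and $\nu=O(n^{1/4})$, the first part of Lemma \ref{onepoint} concludes the proof.
\end{proof}

\subsection{Approximate duality}

Fix $\gamma>0$, sufficiently small in terms of $\alpha$, and fix $\beta\in[\frac13+\frac\gamma2,\frac56]$. Set
\[
L=n^\gamma,\qquad\Delta=n^\beta,\qquad\nu=\Delta L^{-3},\qquad t=e^{-1/\nu},\qquad\tau=nL^{-12}.
\]
On the interval $[0,n]$, let $h_s=\fH(\cdot,s)$ be the $K$-PNG droplet, and let $g_s$ be an independent reflected $t$-PNG droplet.

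\begin{prop}\label{approx}
Assume $\mathsf B(\beta)$. Let $s_0\in[\tau,n-\tau]$, and let $V\in[0,1]$ be a function of $(h_s)_{s\le s_0}$ such that the measure $\E[V;h_{s_0}\in\cdot\,]$ is monotone. Then, uniformly in $s_0$, $V$, and $r\in\mathbb Z$,
\[
\E\big[V;\ \fH(n,n)\le r-\Delta/L\big]\le(1+o(1))\,\E\Big[V;\ \max_{[0,n]}(h_{s_0}+g_{n-s_0})\le r\Big]+\text{negligible}.
\]
\end{prop}

\begin{proof}
We may assume that $r\ge2n-L\Delta$, since otherwise the left side is negligible. We write $X\lesssim Y$ if $X\le L^CY$ for an absolute constant $C$. Define
\[
\Psi(s)=\E\big[V\,D(h_s,g_{n-s})\big]\qquad\text{for }s\in[s_0,n-\tau].
\]

\emph{Step 1: Reduction to a differential inequality.} Since $D$ vanishes unless $G\ge0$, the value $\Psi(s_0)$ is at most the expectation on the right side.

Next apply \eqref{barrier} with $\sqrt{n\tau}$ in place of $n$, along with its upper half for $g_\tau$. Since $(n\tau)^{\beta/2}\le\Delta L^{-2}$, on an overwhelming event we have
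\[
g_\tau(x)\le\fH(x,n-\tau;n,n)+O(\Delta L^{-2})\qquad\text{for all }x\in[0,n].
\]
If moreover $\fH(n,n)\le r-\Delta/L$, then \eqref{triangle} shows that the gap at time $n-\tau$ is at least $\nu L$ everywhere. In that case $1-D$ is negligible. So the left side is at most $\Psi(n-\tau)$, up to a negligible error.

It thus suffices to prove that
\begin{equation}\label{gronwall}
\Psi'(s)\le L^Cn^{-1/3-\alpha}\,\Psi(s)+\text{negligible}.
\end{equation}
Indeed, as $\alpha>2/3$, we have $\exp(L^Cn^{2/3-\alpha})=1+o(1)$ for small $\gamma$.

Fix $s$. Let $p$ be the density of $\E[V;h_s\in\cdot\,]$, which is monotone by Lemma \ref{preserve}. Write $g=g_{n-s}$, and let $\E_g$ denote expectation over $g$. Put
\[
D_j=D(\omega^j,g),\qquad\delta_j=D_j-D_{j+1}\ge0.
\]
By Proposition \ref{duality}, $\Psi'(s)=\E_g\int p\,(\Lambda_w-\Lambda^t)D$, where $w_k=\P[K=k]/\E K$. Lemma \ref{flux} expresses this with the coefficients $c_m-t^m$. Discarding the terms $t^m$ gives
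\begin{equation}\label{psiprime}
\Psi'(s)\le\E_g\int_\Omega\ \sum_{1\le l\le j\le|\omega|}c_{j-l+1}\big(p(\omega^l)-p(\omega^{l-1})\big)\,\delta_j\,d\omega.
\end{equation}

\emph{Step 2: Good configurations.} Let $R=\lceil L^2\sqrt{\Delta n}\,\rceil$. Since $\gamma$ is small, $R$ is less than $\tau L^{-6}$ by a power of $n$. Let $h$ be the height function of $\omega$. We call $(\omega,g)$ \emph{good} if the following hold.
\begin{enumerate}
\item[(a)] For all $x\in[0,n]$, we have $|h(x)-2\sqrt{xs}|+|g(x)-2\sqrt{(n-x)(n-s)}|\le L\Delta$.
\item[(b)] For $x<x'$ within $2R$ of $s$, both $h(x')-h(x)$ and $g(x)-g(x')$ differ from $x'-x$ by at most $L^{14}\big((x'-x)R/n+\sqrt{x'-x}+1\big)$.
\end{enumerate}

Let $\eta$ be the set of particles of $h_s$. We claim that, on an overwhelming event, $(\eta,g)$ is good and remains so after adding any one particle to $\eta$. Property (a) follows from \eqref{barrier}. For $g$ the same argument applies, by Lemma \ref{onepoint} and domination by the PNG droplet.

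Under (a), the chords of $h$ from $x$ to $s+3R$ and from $s-3R$ to $x'$ have slope $1+O(R/\tau)$. Lemma \ref{bridge}, applied on these two intervals, bounds $h(x')-h(x)$ stochastically from below and from above by binomial variables. Chernoff's bound and a union bound over integer $x,x'$ then give (b), with room to spare. The same argument applies to $g$, which proves the claim.

The integrand in \eqref{psiprime} is at most $\sum_lp(\omega^l)$, because $\sum_j\delta_j\le1$. By the claim, the integral of $\sum_lp(\omega^l)$ over pairs that are not good is negligible. We will use this repeatedly to insert or remove the restriction to good pairs.

\emph{Step 3: A pointwise bound.} We show that, for good pairs,
\begin{equation}\label{pointwise}
\delta_j\le\rho\,\mathbf 1_{|j-2s|\le R}\,D_j+e^{-L},\qquad\text{where }\rho\lesssim\frac1{\Delta R}.
\end{equation}
We may assume that $D_j>0$. The configurations $\omega^j$ and $\omega^{j+1}$ differ only in their $j$-th particle. So the first expression in \eqref{Ddef} gives
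\[
D_{j+1}=D'(1-t^k),\qquad D_j=D'(1-t^{k+\sigma}).
\]
Here $D'\in(0,1]$ is the product of the other factors, $k=r-j+1-g(\omega_j)$, and $\sigma=g(\omega_j)-g(\omega_{j+1})$. If $j=|\omega|$, we take $\sigma=\infty$. In particular, $\delta_j\le t^k$.

We have the elementary inequality
\[
2\sqrt{xs}+2\sqrt{(n-x)(n-s)}\le2n-\frac{(x-s)^2}n.
\]
With (a), it gives $k\ge(\omega_j-s)^2/n-2L\Delta$. If $|j-2s|>R$, then (a) also gives $|\omega_j-s|\ge R/L$. Thus $k\ge\nu L$ and $\delta_j\le e^{-L}$.

Suppose now that $|j-2s|\le R$. Then $\omega_j$ is within $(1+o(1))R$ of $s$, and (b) gives $\sigma\lesssim1$. Observe that $R^2/n\lesssim\nu$ and $\sqrt R\lesssim\nu$, the latter because $\Delta\ge n^{1/3}$. By (b), there is thus an integer $m=\lfloor RL^{-C}\rfloor$ such that the $m$ particles of $\omega^j$ following the $j$-th all contribute factors at most $1-t^{k+\nu}$.

Hence $\delta_j\le D'\le\exp(-mt^k/3)$. So either $\delta_j\le e^{-L}$, or $t^k\le3L/m\le1/2$. In the latter case $D'\le2D_j$, and
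\[
\delta_j=D't^k(1-t^\sigma)\le2D_j\cdot\frac{3L}m\cdot\frac\sigma\nu.
\]
This proves \eqref{pointwise}.

\emph{Step 4: Summation by parts.} Let $J=\lfloor2s+R\rfloor$. Define $b_l=CR(J+R-l)^{-\alpha}$ for $l\le J$. Let $b_l$ decrease linearly to $0$ on $[J,J+R]$, and vanish afterwards. If $C$ is large, then $b_l$ is at least the sum of $c_{j-l+1}$ over those $j\ge l$ with $|j-2s|\le R$. Moreover,
\begin{equation}\label{bbounds}
\max_lb_l=O(R^{1-\alpha}),\qquad\sum_{l\ge1}b_l=O(Rn^{1-\alpha}),\qquad\sum_{l\ge1}|b_l-2b_{l+1}+b_{l+2}|=O(R^{-\alpha}).
\end{equation}

For good pairs we have $J+R<|\omega|\le3n$. By \eqref{pointwise} and $D_j\le D_l$, the integrand in \eqref{psiprime} is then, up to a negligible contribution, at most
\[
\rho\sum_lb_lD_l\big(p(\omega^l)-p(\omega^{l-1})\big)=\rho\sum_lp(\omega^l)\big((b_l-b_{l+1})D_l+b_{l+1}\delta_l\big).
\]
Apply \eqref{pointwise} again, now to $\delta_l$, and remove the restriction to good pairs. Then integrate over the position of $\omega_l$. Given $\eta=\omega^l$, it ranges over $(\eta_{l-1},\eta_l)$, where $\eta_0=0$ and $\eta_l=n$ for $l>|\eta|$. We obtain
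\begin{equation}\label{afterparts}
\Psi'(s)\le\rho\,\E\Big[V\,D(\eta,g)\sum_{l\ge1}\big(b_l-b_{l+1}+\rho\,b_{l+1}\mathbf 1_{|l-2s|\le R}\big)(\eta_l-\eta_{l-1})\Big]+\text{negligible}.
\end{equation}

Under (a), we have $|\eta_l-l^2/(4s)|\lesssim\Delta$ for $l\le J+R$. Summing by parts and using \eqref{bbounds},
\[
\sum_l(b_l-b_{l+1})(\eta_l-\eta_{l-1})\le\frac1{2s}\sum_lb_l+L^C\Delta\sum_l|b_l-2b_{l+1}+b_{l+2}|\lesssim Rn^{-\alpha}+\Delta R^{-\alpha}.
\]
The rest of the sum in \eqref{afterparts} is $\lesssim\rho R^{2-\alpha}$. Therefore
\[
\Psi'(s)\le L^C\big(\Delta^{-1}n^{-\alpha}+R^{-1-\alpha}+\Delta^{-2}R^{-\alpha}\big)\Psi(s)+\text{negligible}.
\]
Since $\Delta\ge n^{1/3}$, $R\ge n^{2/3}$, and $\alpha<1$, each of the three terms is at most $n^{-1/3-\alpha}$. This proves \eqref{gronwall}.
\end{proof}

\begin{cor}\label{Konepoint}
The statement $\mathsf B(\frac13+\frac\gamma2)$ holds. Moreover, $n^{-1/3}(\fH(n,n)-2n)$ converges in law to $\cA(0)$, and uniformly in $u\ge0$,
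\begin{equation}\label{Ktail}
\P\big[\fH(n,n)\le2n-un^{1/3}\big]\le Ce^{-cu}+\text{negligible}.
\end{equation}
\end{cor}

\begin{proof}
Assume $\mathsf B(\beta)$. Apply Proposition \ref{approx} with $V=1$ and $s_0=\tau$, and bound the maximum from below by its value at $x=\tau$. On an overwhelming event, $h_\tau(\tau)\ge2\tau-O(\Delta L^{-4})$. So for all real $u$,
\begin{equation}\label{boot}
\P\big[\fH(n,n)\le2n-u-2\Delta/L\big]\le(1+o(1))\,\P\big[\fH^t(n-\tau,n-\tau)\le2(n-\tau)-u\big]+\text{negligible}.
\end{equation}
By Lemma \ref{onepoint}, the right side is negligible for $u=\Delta/L+n^{1/3+\gamma/2}$. Thus $\mathsf B(\beta)$ implies $\mathsf B(\max\{\beta-\gamma,\frac13+\frac\gamma2\})$. Starting from Lemma \ref{base}, we reach $\beta=\frac13+\frac\gamma2$ in finitely many steps.

For this $\beta$, both $\Delta/L$ and $\nu\log n$ are $o(n^{1/3})$. So \eqref{boot} and Lemma \ref{onepoint} give \eqref{Ktail} and one half of the Tracy--Widom limit. The other half follows from $\fH(n,n)\preceq\fH^0(n,n)$.
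\end{proof}

\section{Convergence to the Directed Landscape}\label{Landscape}

In this section we prove our two main theorems. Recall the scaling \eqref{scaling}.

\begin{thm}\label{mainK}
Consider the $K$-PNG model, where $K$ has a fixed law with finite mean.
\begin{enumerate}
\item Suppose that $\E K^a<\infty$ for some $a>5/3$. Then the fields $\cH_N$ can be coupled with $\cL$ so that $\sup|\cH_N-\cL|\to0$ in probability on every compact subset of $\R^4_\uparrow$.
\item If $\cH_N(0,0;0,1)$ converges in law to $F_{\mathrm{TW}}$, then $\E(K-m)_+=o(m^{-2/3})$.
\end{enumerate}
\end{thm}

\begin{thm}\label{maint}
Consider the $t$-PNG model with $t=t_N\in(0,1)$ and $(1-t)^3N\to\infty$. Let $d_N$ be as in \eqref{nu}.
\begin{enumerate}
\item The fields $\cH_N+N^{-1/3}d_N$ converge to $\cL$ in finite-dimensional distributions.
\item Evolve admissible profiles from time $0$, using the same marked nucleations, and suppose that their limit satisfies $f(z)\ge-C(1+|z|)$. Jointly with the convergence above, their rescaled heights at finitely many points $(y,s)$ with $s>0$ converge in law to $\sup_z\{f(z)+\cL(z,0;y,s)\}$.
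\end{enumerate}
\end{thm}

We treat two settings together. Setting I is that of the first part of Theorem \ref{mainK}, with $d_N=0$. Setting II is that of Theorem \ref{maint}. Proposition \ref{onetime} applies in both, by Corollary \ref{Konepoint} and Lemma \ref{onepoint}.

\subsection{The droplet at several times}

\begin{prop}\label{multitime}
In either setting, for $0<s_1<\cdots<s_k$, the processes $\sh_N^{s_i}$ converge jointly in law to $\cL(0,0;\cdot,s_i)$, uniformly on compact sets.
\end{prop}

\begin{proof}
We use induction on $k$. Proposition \ref{onetime} gives the case $k=1$ and tightness in general. Write $s'=s_{k-1}$ and $s=s_k$.

Let $V=\prod_{i<k}v_i(\sh_N^{s_i})$, where each $v_i$ is a continuous increasing function of finitely many values, with range in $(0,1]$. Let $\P^V$ be the law tilted by $V$, and tilt the law of $\cL$ in the same way. Such products approximate the indicators of upper orthants. So it suffices to show that, under the tilted laws, $\sh_N^s$ converges to $\cL(0,0;\cdot,s)$ in finite-dimensional distributions.

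By repeated use of Lemma \ref{preserve}, the law of the droplet at time $s'N$ under $\P^V$ is monotone. Theorem \ref{compare} therefore gives \eqref{restart} under $\P^V$, with $s'$ in place of $\delta$. By the induction hypothesis, the first part of Proposition \ref{onetime}, and Proposition \ref{DVthm}, its right side converges to
\[
\sup_z\big\{\cL(0,0;z,s')+\cL(z,s';\cdot,s)\big\}=\cL(0,0;\cdot,s).
\]
By Lemma \ref{order}, it remains to check that, for all $y$ and $u$,
\begin{equation}\label{lowerV}
\limsup_{N\to\infty}\P^V\big[\sh_N^s(y)\le u\big]\le\P^V\big[\cL(0,0;y,s)\le u\big].
\end{equation}

In Setting II, this follows from Proposition \ref{general}, applied to the random profile at time $s'N$ with $b_N=-d_N$.

In Setting I, use a map $(x_1,x_2)\mapsto(ax_1,x_2/a)$ to send $\pi_N(y,s)$ to a point $(n,n)$. Apply Proposition \ref{approx} with $\beta=\frac13+\frac\gamma2$ and $s_0=ns'/s$. Since $\Delta/L=o(N^{1/3})$, we get
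\[
\P^V\big[\sh_N^s(y)\le u\big]\le\P^V\Big[\sup_z\big\{\sh_N^{s'}(z)+g_N(z)\big\}\le u+o(1)\Big]+o(1).
\]
Here $g_N$ is an independent rescaled reflected $t$-PNG droplet with $\nu\log N=o(N^{1/3})$. By Proposition \ref{onetime}, it converges to $\cL(\cdot,s';y,s)$, which gives \eqref{lowerV}.
\end{proof}

\subsection{All starting points}

\begin{prop}\label{fdd}
In either setting, $\tH_N$ converges to $\cL$ in finite-dimensional distributions.
\end{prop}

\begin{proof}
Let $Q$ be a countable dense subgroup of $\R$ containing the coordinates of the points under consideration. Let $\mathcal M$ be a subsequential limit of $\tH_N$ on $Q^4\cap\R^4_\uparrow$. It has independent increments. By Proposition \ref{multitime} and translation invariance, $\mathcal M(\bp;\cdot)$ has the law of $\cL(\bp;\cdot)$. By Proposition \ref{DZthm}, it remains to verify the triangle inequality. In Setting I it follows from \eqref{triangle}.

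In Setting II, \eqref{triangle} loses the amount $N^{-1/3}d_N$, which need not be small. Fix points $\bo$, $\bp=(x,s)$, and $\bq$ with increasing times, and fix $\eps>0$. For small $\delta>0$, consider at time $s+\delta$ the rescaled profiles
\[
f_N=\tH_N(\bo;\cdot,s+\delta),\qquad f_N'=\tH_N(\bo;\bp)+\tH_N(\bp;\cdot,s+\delta)-2\eps.
\]
In the second, we round the constant so that it is an integer shift of the droplet from $\pi_N\bp$. Their evolutions at $\bq$ are $\tH_N(\bo;\bq)$ and $\tH_N(\bo;\bp)+\tH_N(\bp;\bq)-2\eps+o(1)$.

By continuity, \eqref{shape}, and scaling, each of the events
\begin{align*}
\cL(\bo;z,s+\delta)&\ge\cL(\bo;\bp)-\eps-\delta^{-1/2}(z-x)^2\quad\text{for all }z,\\
\cL(\bp;z,s+\delta)&\le\eps-\delta^{-1/2}(z-x)^2\quad\text{for all }z
\end{align*}
has probability tending to $1$ as $\delta\to0$. Each event involves only one starting point. So by Proposition \ref{multitime}, any joint subsequential limit $(f,f')$ satisfies $f'\le f$ with probability tending to $1$ as $\delta\to0$. Corollary \ref{asymono} then gives
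\[
\mathcal M(\bo;\bp)+\mathcal M(\bp;\bq)-2\eps\le\mathcal M(\bo;\bq)
\]
with probability tending to $1$. Letting $\delta\to0$ and then $\eps\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maint}]
The first part is Proposition \ref{fdd}. For the second, fix $(y,s)$, and let $(X,\cL)$ be a joint subsequential limit of the rescaled height and the field.

Fix a rational $z$ and $\eps>0$, and compare the given profile at time $0$ with
\[
f'_N=f(z)-\eps+\tH_N(z,-\delta;\cdot,0).
\]
As above, its limit lies below $f$ with probability tending to $1$ as $\delta\to0$. Corollary \ref{asymono} and the continuity of $\cL$ yield $X\ge f(z)-\eps+\cL(z,0;y,s)$. Hence $X\ge\sup_z\{f(z)+\cL(z,0;y,s)\}$. The two sides have the same law by Proposition \ref{general}, so they are equal almost surely.
\end{proof}

\subsection{Uniform convergence and the exponent $5/3$}

\begin{proof}[Proof of Theorem \ref{mainK}]
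For $\bp=(z,s)$ and $j\ge1$, put
\[
\bp_j^\pm=\big(4^{-j}\lfloor4^jz\rfloor,\ 8^{-j}(\lfloor8^js\rfloor\pm2)\big).
\]
Let $\bp$ range over a bounded set, and let $J$ be the largest integer with $8^{-J}\ge N^{-3/4}$. For $j<J$, the pairs $(\bp^+_{j+1},\bp_j^+)$ and $(\bp_j^-,\bp^-_{j+1})$ take $O(32^j)$ values. Each has time separation between $8^{-j}/2$ and $3\cdot8^{-j}$, and spatial separation at most $4^{-j}$.

By \eqref{Ktail}, we have $\cH_N\ge-2^{-j/2}$ at each such pair, outside an event of probability $C\exp(-c2^{j/2})$ plus a quantity negligible in $N$. Since heights are nonnegative, $\cH_N(\bp;\bp_J^+)$ and $\cH_N(\bp_J^-;\bp)$ are at least $-O(N^{-1/12})$.

Fix $\eps>0$. By a union bound and \eqref{triangle}, for all large $j$ and then all large $N$, with probability at least $1-\eps$ we have
\[
\cH_N(\bp;\bp_j^+)\ge-\eps\quad\text{and}\quad\cH_N(\bp_j^-;\bp)\ge-\eps\qquad\text{for all }\bp.
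\]
On this event, \eqref{triangle} gives
\[
\cH_N(\bp_j^+;\bq_j^-)-2\eps\le\cH_N(\bp;\bq)\le\cH_N(\bp_j^-;\bq_j^+)+2\eps.
\]
By Proposition \ref{fdd} and Skorokhod's theorem, we can couple the fields so that $\cH_N\to\cL$ almost surely at all dyadic points. The last display and the continuity of $\cL$ prove the first part.

For the second part, let $m=3N$, and replace every mark $k$ by $\min\{k,m\}$. This does not affect the droplet in $[0,N]$ while it has fewer than $m$ particles. So it does not change the event $\{\fH(N,N)\ge2N\}$. The new weights satisfy $A_j\le1-c_m$ for all $j$. By Theorem \ref{compare},
\[
\P\big[\fH(N,N)\ge2N\big]\le\P\big[\fH^0(N,(1-c_m)N)\ge2N\big].
\]
If $N^{2/3}c_{3N}\ge c>0$ along a subsequence, then along it the right side is at most $1-F_{\mathrm{TW}}(c)+o(1)$. This is incompatible with the convergence of the left side to $1-F_{\mathrm{TW}}(0)$. Since $c_m$ is nonincreasing, we conclude that $c_m=o(m^{-2/3})$.
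\end{proof}

\appendix

\section{Patience Sorting with Skips}\label{Sort}

In this appendix we restate the one-point part of Theorem \ref{mainK} for a card game. Deal a uniformly shuffled deck of $n$ cards, and draw an independent copy of $K$ for each card. Among the piles whose top cards exceed the current card, place it on the one with the $K$-th smallest top card. If there are fewer than $K$ such piles, start a new one. Let $\Pi_n$ be the final number of piles.

For $K=1$ this is ordinary patience sorting \cite{AD}. For geometric $K$ it is the version with errors from \cite[Appendix A]{ABW}.

\begin{cor}
If $\E K^a<\infty$ for some $a>5/3$, then for all $u\in\R$,
\[
\lim_{n\to\infty}\P\bigg[\frac{\Pi_n-2\sqrt{n\,\E K}}{(n\,\E K)^{1/6}}\le u\bigg]=F_{\mathrm{TW}}(u).
\]
\end{cor}

\begin{proof}
Give the cards independent uniform labels, so that $\Pi_n$ is nondecreasing in $n$. The top cards evolve as the particles of the droplet. Thus $\fH(N,N)$ has the law of $\Pi_Z$, where $Z$ is an independent Poisson variable with mean $N^2/\E K$.

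The two choices $N^2/\E K=n\pm n^{3/5}$ place $Z$ on either side of $n$ with probability tending to $1$. They change $2N$ by only $O(n^{1/10})=o(n^{1/6})$. The result now follows from Corollary \ref{Konepoint}.
\end{proof}

\end{document}
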